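\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZF}{\mathbf{ZF}}
\newcommand{\ZFC}{\mathbf{ZFC}}
\newcommand{\DC}{\mathbf{DC}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\sq}{\subseteq}
\newcommand{\ext}{\sqsubseteq}
\newcommand{\res}{{\restriction}}
\newcommand{\ang}[1]{\langle #1\rangle}
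\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Col}{Col}

\title{Projective measurability without the Baire property\\
from an inaccessible cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Starting from one inaccessible cardinal, we define a model of $\ZFC$ in
which every set of reals definable from a countable sequence of ordinals
is Lebesgue measurable, while a lightface $\Delta^1_3$ set lacks the Baire
property. The tool is a product of Jensen-type forcings which adds no
generic branches except the intended ones. Friedman and Schrittesser
obtained such a model from a Mahlo cardinal and asked for the exact
consistency strength. It is that of an inaccessible.
\end{abstract}

\section{Introduction}

Lebesgue measurability and the Baire property are two classical regularity
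properties of sets of reals. By Solovay~\cite{So}, it is consistent
relative to an inaccessible cardinal that all projective sets have both.
Shelah~\cite{Sh84} showed that the inaccessible can be dropped for category
but not for measure: if all $\mathbf\Sigma^1_3$ sets are measurable then
$\om_1$ is inaccessible in $L$. Measure is also the stronger property at
the second level, since measurability of all $\mathbf\Sigma^1_2$ sets
implies that they all have the Baire property (Bartoszy\'nski~\cite{Ba},
Raisonnier and Stern~\cite{RS}).

It proved hard to refute this implication for the whole projective
hierarchy. Shelah~\cite{Sh85} used an inaccessible to get a model of
$\ZF+\DC$ in which all sets are measurable and some set lacks the Baire
property, but that set is not projective. Judah and Spinas~\cite{JSp}
separated the two properties for $\mathbf\Delta^1_4$ sets, also from an
inaccessible. Finally Friedman and Schrittesser~\cite{FS} proved that the
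following theory is consistent relative to a \emph{Mahlo} cardinal:
\begin{itemize}
\item[(FS)] $\ZFC$ holds, every set of reals definable from an
$\om$-sequence of ordinals (in particular every projective set) is Lebesgue
measurable, and some $\Delta^1_3$ set lacks the Baire property.
\end{itemize}
The class $\Delta^1_3$ is optimal by the second-level implication. The list
of open problems in their memoir begins with this one.

\begin{question}[{\cite[Section 1.2]{FS}}]\label{Q}
What is the exact consistency strength of (FS)?
\end{question}

We show that the Mahlo cardinal is not needed.

\begin{theorem}\label{main}
Suppose that $L$ has an inaccessible cardinal. Then some generic extension
of $L$ has an inner model of $\ZF+\DC+V=L(\RR)$ in which
\begin{enumerate}
\item[\rm(i)] every set of reals is Lebesgue measurable;
\item[\rm(ii)] some lightface $\Delta^1_3$ set $\Gamma\sq\om^\om$ meets every
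superperfect set and has countable intersection with every compact set.
\end{enumerate}
\end{theorem}

Neither $\Gamma$ nor its complement includes a superperfect set. Hence
$\Gamma$ does not have the Baire property. For the same reason it is not
Miller or Laver measurable, and its copy in $[\om]^\om$ is not Ramsey.

\begin{corollary}\label{equi}
The theory {\rm(FS)} is equiconsistent with $\ZFC\,+$ ``there is an
inaccessible cardinal''.
\end{corollary}

Our starting point is the method of Kanovei and Lyubetsky~\cite{KL}. They
build in $L$ a product of variants of Jensen's forcing~\cite{J}, by steps
generic over small initial segments of $L$, and prove that the only generic
reals in the extension are those added by the factors. A submodel which
omits some of these reals can therefore define which ones were omitted.

Jensen's reals are of no use for Question~\ref{Q}, because $\om_1^L$ must be
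collapsed. We run the construction instead for trees of height $\ka^+$,
where $\ka$ is inaccessible (compare~\cite{JJ} for trees of height $\om_1$),
and we code each generic branch by a bounded subset of $\ka$. All factors
use the same trees, so a coded real carries no ordinal label. Moreover, all
the coding is done by one product lying in $L$, and the reals to be coded
merely select a submodel. In this way we avoid the iterated Jensen coding
and the amalgamation of forcing notions on which \cite{FS} rests.

Several other ingredients have known sources. The scheme of coding tree
branches by reals is that of~\cite{FS}. Sections~\ref{rows}--\ref{prod}
give a self-contained version of Jensen coding~\cite{BJW} over $L$ below the
least inaccessible. It uses almost disjoint coding~\cite{JS} and David's
trick~\cite{Da}, and it takes theories of Skolem hulls as codes at limit
cardinals, an idea of Friedman~\cite{Fr}. Playing unbounded reals against
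random reals goes back to~\cite{Sh85} and is also used in~\cite{FS}. Our
mutual genericity argument follows the pattern of the balanced forcing of
Larson and Zapletal~\cite{LZ}, who treat Shelah's theorem in that
framework. The relation $\Vdash^*$ of Section~\ref{meas} is a form of
Robinson's infinite forcing~\cite{Ro}. For standard facts see~\cite{Je}.

\section{Trees with no unintended branches}\label{trees}

\textbf{The ground model of Sections \ref{trees}--\ref{prod} is $L$.}
Throughout the paper $\ka$ is the \emph{least} inaccessible cardinal of $L$.
Cardinals, cofinalities and successors are those of $L$ unless another model
is named.

The theory $\ZF^-$ omits Power Set and includes Collection. A \emph{level}
is a set $L_\beta\models\ZF^-$. An ordinal $\beta$ is \emph{suitable} if
$L_\beta$ is a level which has a least inaccessible $\ka_\beta$, and the
successor of $\ka_\beta$ in $L_\beta$ exists and is its largest cardinal.
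The largest suitable ordinal is $\ka^{++}$.

We define a tree $T_0\sq2^{<\ka^+}$ and trees $T_k$, $1\le k<\om$, whose
nodes are pairs $\ang{s,t}$ of binary strings of equal length with
$s\in T_0$. There will be at most $\ka$ nodes of each length. A
\emph{branch} always means a cofinal branch. Call $t$ a
\emph{$k$-companion} of $s\in T_0$ if $\lh t\le\lh s$ and
$\ang{s\res\lh t,t}\in T_k$. We maintain the following.
\begin{itemize}
\item[$(*)$] Every $s\in T_0$ has extensions in $T_0$ of all greater
lengths. Every $k$-companion of $s$ extends to a $k$-companion of $s$ of
length $\lh s$.
\end{itemize}

\begin{definition}\label{dT}
Begin with the empty nodes. At successor steps take all one-step extensions.
At limit steps of cofinality less than $\ka$ take all strings, or pairs,
whose proper restrictions are nodes.

Now let $\cf\al=\ka$. For $0<j=\om\xi+n<\ka$ put $k(j)=\max\{n,1\}$. Let
$\QQ_\al$ consist of the matrices $\ang{\tau_{ij}}_{i,j<\ka}$ of strings
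shorter than $\al$, fewer than $\ka$ of them nonempty, such that
$\tau_{i0}\in T_0$ and $\tau_{ij}$ is a $k(j)$-companion of $\tau_{i0}$ for
$j>0$. Under entrywise extension this forcing is ${<}\ka$-closed. Let
$\mathfrak M_\al$ be the least level which contains $\QQ_\al$ and in which
$|\al|=\ka$. It has size $\ka$. Take the $<_L$-least $\QQ_\al$-generic
filter over $\mathfrak M_\al$, and let $u_{ij}\in2^\al$ be the unions of its
entries. The nodes of length $\al$ in $T_0$ are the strings $u_{i0}$. Those
in $T_k$ are the pairs $\ang{u_{i0},u_{ij}}$ with $k(j)=k$.
\end{definition}

Property $(*)$ is preserved by closure at the limits of small cofinality.
It is preserved by genericity at the other limits, since any node or
companion can be put in an unused entry.

\begin{remark}\label{loc}
Every suitable $L_\beta$ has its own trees $T_k^\beta$. If $\beta\le\chi$
are suitable and $\ka_\beta=\ka_\chi$, then $T^\beta_k$ is the part of
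$T^\chi_k$ below $(\ka_\beta^+)^{L_\beta}$. Indeed the two models have the
same bounded subsets of $\ka_\beta$, so they perform each of these steps in
the same way.
\end{remark}

For bounded $I\sq\ka$ let $\QQ(I)$ consist of the matrices
$\ang{\tau_{ik}}_{i\in I,\,k<\om}$ such that $\tau_{i0}\in T_0$ and
$\tau_{ik}$ is a $k$-companion of $\tau_{i0}$ for $k\ge1$. It adds strings
$b_{ik}$ of length $\ka^+$.

\begin{lemma}\label{only0}
$\QQ(I)$ preserves $\ka^+$. In the extension, the only branches of $T_k$,
$k\ge1$, are the pairs $\ang{b_{i0},b_{ik}}$, $i\in I$.
\end{lemma}

\begin{proof}
Given a condition $\tau$ and a name $\dot y$, take $X\prec L_{\ka^{+++}}$ of
size $\ka$, closed under ${<}\ka$-sequences, with
$\ka\cup\{\tau,\dot y\}\sq X$. Then $\al=X\cap\ka^+$ has cofinality $\ka$.
It is a cardinal in the transitive collapse of $X$, so this collapse is
included in $\mathfrak M_\al$. By genericity there is an injection
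$e:I\to\ka$ such that $\tau^*=\ang{u_{e(i)k}}_{i\in I,\,k<\om}$ extends
$\tau$. Via $e$, the set $\QQ(I)\cap X$ is a complete subforcing of
$\QQ_\al$. Therefore $g=\{\tau'\in\QQ(I)\cap X:\tau^*\le\tau'\}$ is generic
over $\mathfrak M_\al$, and it meets every dense set which belongs to $X$.
In particular, if $\dot y$ names a map $\ka\to\ka^+$ then $\tau^*$ forces it
to be bounded by $\al$.

Suppose that $\tau$ forces $\dot y$ to be a branch of $T_k$ other than the
listed ones. Then $\tau^*$ decides $\dot y\res\al$, and the value is a node
$\ang{u_{i'0},u_{i'j}}\in\mathfrak M_\al[g]$ with $k(j)=k$. The matrices with
empty entry at $\ang{i',j}$ form a complete subforcing of $\QQ_\al$. It does
not add $u_{i'j}$, because the next bit of a companion can be chosen freely
after the other entries have been extended. Hence
$\ang{i',j}\in e[I]\times\om$, that is, $i'=e(i)$ for some $i$, and $j=k$.
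But a condition in $g$ decides a place at which $\dot y$ and
$\ang{b_{i0},b_{ik}}$ differ. This place is in $X$, hence below $\al$, a
contradiction.
\end{proof}

\section{Records, lists, rows}\label{rows}

Our next aim is to code a branch by a bounded subset of $\ka$. The choice of
$\ka$ enters through the following lemma.

\begin{lemma}\label{hull}
Let $X\prec L_\theta$, where $\theta>\ka$ is regular, and let $\mu\sq X$ be
an uncountable cardinal. If $X$ meets $[\mu,\ka)$ then $\mu\in X$.
\end{lemma}

\begin{proof}
Otherwise $\nu=\min(X\cap[\mu,\ka))$ satisfies $X\cap\nu=\mu<\nu$. If
$\cf\nu<\nu$ then $\cf\nu<\mu$, so $X$ is cofinal in $\nu$, which is
impossible. If $\nu=\eta^+$ then $\eta<\mu$, so $\nu\le\mu$. Hence $\nu$ is
an inaccessible below $\ka$, a contradiction.
\end{proof}

Sentences with ordinal constants are coded by ordinals through G\"odel
pairing. Thus for an uncountable cardinal $\mu$, a sentence has code below
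$\mu$ iff all its constants are below $\mu$.

\begin{definition}
Let $\mu<\ka$ be an uncountable cardinal. A \emph{$\mu$-record} is the theory
$r\sq\mu$ of a structure $\ang{L_\xi;\in,x,\al}_{\al<\mu}$ in which every
element is definable, where $L_\xi$ is a level, $\xi>\mu$, and
$x=\ang{d,z}$ for a function $d$ defined at $\mu$. The structure is
determined by $r$. The \emph{height} of $r$ is $\hgt r=\xi<\mu^+$, and its
\emph{content} is $d(\mu)$.

A \emph{$\mu$-list} is a set $S$ of $\mu$-records of distinct heights, each
height being greater than the supremum of the smaller ones. Its length
$\lh S$ is the supremum of the heights. For $\al<\lh S$ let $S(\al)$ be the
record in $S$ of least height above $\al$. Put
$S\res\ga=\{r\in S:\hgt r<\ga\}$. Say that $S$ \emph{accumulates} at $\ga>0$
if $\lh(S\res\ga)=\ga$, and that $S$ is \emph{complete} if $\lh S=\mu^+$.

The \emph{word} of $S$ is the binary string $w$ of length $\mu\cdot\lh S$
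such that $w(\mu\cdot\al+\eta)=1$ iff $\eta\in S(\al)$, for $\eta<\mu$. It
determines $S$. The \emph{marks} of $S$ are the binary strings of length
greater than $\mu$ which belong to the content of some $r\in S$. The
\emph{top marks} of $S$ are the binary strings of length exactly $\mu$ in
the content of $S(0)$.
\end{definition}

\begin{remark}\label{kill}
Suppose that a $\mu$-record $r$ belongs to a transitive model of $\ZF^-$ of
height $\beta$. That model can collapse the term model of $r$, so
$\hgt r<\beta$. Hence $r\in L_\beta$, and $\hgt r$ has cardinality $\mu$ in
$L_\beta$.
\end{remark}

For regular $\nu\le\ka$ let $\ang{a^\nu_\xi}_{\xi<\nu^+}$ enumerate $2^\nu$
in the order $<_L$. For a set $K$ of strings define
$R_\nu(K)\in2^{\nu^+}$ by
\[
R_\nu(K)(\xi)=1\iff\{\al<\nu:a^\nu_\xi\res\al\in K\}
\text{ is bounded in }\nu .
\]

For a singular cardinal $\la<\ka$ and $\delta<\la^+$, let
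$\mathfrak N^\la_\delta$ be the least level containing $\la$ and $\delta$ in
which $\la$ is singular and $|\delta|\le\la$. It has size $\la$. So there is
a $<_L$-least function $f^\la_\delta\in\prod_{\mu<\la}\mu^+$ which eventually
dominates all members of this product lying in $\mathfrak N^\la_\delta$.
Here $\mu$ ranges over infinite cardinals. Suppose that $\beta\le\chi$ are
suitable, $\la<\ka_\beta$ is a singular cardinal of $L_\chi$, and
$\delta<(\la^+)^{L_\beta}$. Then $L_\beta$ and $L_\chi$ compute the same
$\mathfrak N^\la_\delta$, and hence the same $f^\la_\delta$.

\begin{definition}
Let $\sg<\ka$ be an infinite successor cardinal. A \emph{row} with base $\sg$
consists of
\begin{itemize}
\item[$-$] a cardinal $\rho\in[\sg,\ka)$, called the \emph{top}, and nonempty
$\mu$-lists $S_\mu$ with $\lh S_\mu<\mu^+$, for all cardinals
$\mu\in[\sg,\rho)$; for other $\mu$ we put $S_\mu=\varnothing$;
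\item[$-$] a string $t\in2^{<\ka^+}$;
\item[$-$] \emph{restraints} $F_\nu$, for all regular $\nu\in(\sg,\ka]$.
\end{itemize}
If $\nu=\mu^+$, let $w_\nu$ be the word of $S_\nu$ and $K_\nu$ the set of
marks of $S_\mu$. Let $w_\ka=t$, and let $K_\ka$ be the set of top marks of
all the lists. Thus $|K_\nu|<\nu$ in each case. We require the following,
where $\la$ is any limit cardinal in $(\sg,\ka)$.
\begin{itemize}
\item[(r1)] $F_\nu\sq\{\xi:w_\nu(\xi)=1\}$ and $|F_\nu|<\nu$.
\item[(r2)] If $r\in S_\la$ and $\delta=\lh(S_\la\res\hgt r)$, then
$S_\mu(f^\la_\delta(\mu))$ is defined and equals $r\cap\mu$ for all large
$\mu<\la$.
\item[(r3)] If $\delta=\lh S_\la$ then $\lh S_\mu\le f^\la_\delta(\mu)$ for
all large $\mu<\la$.
\end{itemize}
A row $q$ \emph{extends} a row $p$ if its string and its lists end-extend
those of $p$, its restraints include those of $p$, and no string in
$K^q_\nu\smallsetminus K^p_\nu$ is an initial segment of any $a^\nu_\xi$ with
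$\xi\in F^p_\nu$.
\end{definition}

\begin{definition}[decoding]
Let $N$ be a transitive model of $\ZF^-$ of suitable height $\beta$. All
notions are now understood in $L_\beta$, except that lists need only belong
to $N$. Given a complete $\mu_0$-list $Z_{\mu_0}\in N$, the model $N$ tries
to define complete $\mu$-lists $Z_\mu$ for $\mu_0<\mu<\ka_\beta$, and then an
output.
\begin{itemize}
\item[(d1)] If $\nu=\mu^+$ then $Z_\nu$ is the list with word $R_\nu(K)$,
where $K$ is the set of marks of $Z_\mu$.
\item[(d2)] If $\la$ is a limit cardinal then the records of $Z_\la$ are
found one by one. If those found so far form a list of length
$\delta<\la^+$, the next is the $\la$-record $r$ of height above $\delta$
with $r\cap\mu=Z_\mu(f^\la_\delta(\mu))$ for all large $\mu<\la$.
\item[(d3)] The \emph{output} is $R_{\ka_\beta}(K)$, where $K$ is the set of
top marks of all the lists $Z_\mu$.
\end{itemize}
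The decoding fails if some required object does not exist. Its course depends
only on $\beta$, $\mu_0$ and $Z_{\mu_0}$. Say that $N$ \emph{$k$-accepts}
$\ang{\mu_0,Z,Z'}$ if $Z,Z'$ are complete $\mu_0$-lists in this sense, both
decodings succeed, and the two outputs form a branch of $T^\beta_k$.
\end{definition}

Note that (d3) uses only the first records $Z_\mu(0)$, and that any bounded
part of them can be ignored.

\section{Blocks and their extensions}\label{blocks}

\begin{definition}
A \emph{block} with base $\sg$ is an $\om$-sequence of rows with base $\sg$.
The data of the $k$th row are written $\rho_k,S_{k\mu},t_k$, and so on. For
every $k\ge1$ we require the following.
\begin{itemize}
\item[(b1)] $t_0\in T_0$, the string $t_k$ is a $k$-companion of $t_0$,
$\rho_k\le\rho_0$, and $\lh S_{k\mu}\le\lh S_{0\mu}$ for all $\mu$.
\item[(b2)] Suppose that $S_{0\mu}$ and $S_{k\mu}$ both accumulate at $\ga$,
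that $\beta$ is suitable with $(\mu^+)^{L_\beta}=\ga$ and $\mu<\ka_\beta$, and
that $N=L_\beta[S_{0\mu}\res\ga,S_{k\mu}\res\ga]$ satisfies $\ZF^-$. Then $N$
$k$-accepts $\ang{\mu,S_{0\mu}\res\ga,S_{k\mu}\res\ga}$.
\item[(b3)] Suppose that $\la\in(\sg,\rho_k]$ is a limit cardinal, that
$\beta$ is suitable with $\ka_\beta=\la$, and that
$N=L_\beta[\ang{S_{0\mu}(0),S_{k\mu}(0)}_{\sg\le\mu<\la}]$ satisfies $\ZF^-$.
Then (d3), applied in $N$ to these two sequences of first records, yields a
branch of $T^\beta_k$.
\end{itemize}
The forcing $\PP_\sg$ consists of all blocks with base $\sg$, ordered row by
row.
\end{definition}

Clauses (b2) and (b3) are David's trick. The forcing $\PP_\sg$ is a subset of
$L_{\ka^+}$, definable in $L_{\ka^{++}}$ from $\sg$. A generic filter yields
strings $b_k$, the unions of the $t_k$.

\begin{lemma}\label{append}
Let $p\in\PP_\sg$, and let $\rho<\ka$ be a successor cardinal not below the
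tops of $p$. For $k<\om$ and cardinals $\mu\in[\sg,\rho)$ let
$\al_\mu<\mu^+$, and let $d_k(\mu)\sq2^{<\mu^+}$ have size at most $\mu$.
Then one can append to each $S_{k\mu}$, $\sg\le\mu<\rho$, one record with
content $d_k(\mu)$ and height above $\al_\mu$, so that the result is a block.
\end{lemma}

\begin{proof}
Let $z=\ang{p,\rho,\ang{d_k}_k,\ang{\al_\mu}_\mu}$, and let $Y_\mu$ be the
Skolem hull of $\mu\cup\{z\}$ in $L_{\ka^{++}}$, with collapse
$L_{\xi_\mu}$. By Lemma~\ref{hull}, $\mu\in Y_\mu$. So $Y_\mu\cap\mu^+$ is an
ordinal above $\al_\mu$ and all $\lh S_{k\mu}$, and the collapse fixes
$d_k(\mu)$. Append to $S_{k\mu}$ the theory $r_{k\mu}$ of
$\ang{L_{\ka^{++}};\in,\ang{d_k,z},\al}_{\al<\mu}$. It is a $\mu$-record with
height $\xi_\mu$ and content $d_k(\mu)$, and $r_{k\mu}=r_{k\la}\cap\mu$
whenever $\mu<\la<\rho$.

Let $\la\in(\sg,\rho)$ be a limit cardinal and let $\delta$ be the old length
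of $S_{k\la}$. For large $\mu<\la$ the hull $Y_\mu$ contains $\la$, hence
$f^\la_\delta$. Together with (r3) for $p$ this gives
$\lh S_{k\mu}\le f^\la_\delta(\mu)<\xi_\mu$ for large $\mu$, which proves
(r2) for $r_{k\la}$. The function $\mu\mapsto\xi_\mu$ below $\la$ is computed
from $r_{k\la}$. It therefore belongs to $\mathfrak N^\la_{\xi_\la}$, which
proves (r3).

Clauses (r1) and (b1) are clear. So is (b2), since no new accumulation points
arise. A new instance of (b3) has $\rho_k<\la<\rho$, where $\rho_k$ is the
old top. Its model $N$ would contain
$r_{k\la}=\bigcup_{\rho_k\le\mu<\la}r_{k\mu}$, so that $\xi_\la<\beta$ by
Remark~\ref{kill}. But $\la$ is singular in $L_{\xi_\la}$, contrary to
$\la=\ka_\beta$. Thus there are no new instances.
\end{proof}

A \emph{task} is a triple $\ang{\nu,\xi,\al}$ with $\nu\in(\sg,\ka]$ regular,
$\xi<\nu^+$ and $\al<\nu$. A block \emph{settles} it if, in each row,
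\begin{itemize}
\item[$-$] either $\xi\in F_\nu$, or else $w_\nu(\xi)=0$ and $K_\nu$ contains
an initial segment of $a^\nu_\xi$ longer than $\al$;
\item[$-$] $\lh S_\mu>\al$ in case $\nu=\mu^+$, and the top exceeds $\al$ in
case $\nu=\ka$.
\end{itemize}
A settled task remains settled in stronger blocks.

\begin{lemma}\label{settle}
Let $\mathcal U$ be a set of fewer than $\ka$ tasks, which for each $\nu$ has
fewer than $\nu$ tasks beginning with $\nu$. Then every block has an
extension which settles all tasks in $\mathcal U$.
\end{lemma}

\begin{proof}
Lengthen the strings $t_k$ by $(*)$ and apply Lemma~\ref{append} with empty
contents. In this way we secure the second clause and make all relevant
values $w_\nu(\xi)$ defined. Put into $F_\nu$ those $\xi$ whose value is $1$.

If the value is $0$ then $\xi\notin F_\nu$. As $|F_\nu|<\nu$, every long
enough proper initial segment of $a^\nu_\xi$ is allowed as a new element of
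$K_\nu$. Choose one longer than $\al$. If $\nu=\mu^+$, choose it longer than
$\mu$ and put it in $d_k(\mu)$. If $\nu=\ka$, let its length be a cardinal
$\mu$ above $|\mathcal U|$ and the present tops, and put it in $d_k(\mu)$.
Apply Lemma~\ref{append} once more. Only the chosen marks are added, so we
obtain an extension.
\end{proof}

Let $\la\in[\sg,\ka)$ be a successor cardinal. A block \emph{reaches} $\la$
if all its tops are at least $\la$. Such blocks form an open dense set. The
\emph{lower part} of such a block at $\la$ consists of the lists $S_{k\mu}$
with $\mu<\la$, which we call the \emph{stem}, and the restraints $F_{k\nu}$
with $\nu\le\la$. The remaining data form the \emph{upper part}.

\begin{lemma}\label{split}
Let $p$ reach $\la$. Its upper part belongs to $\PP_\la$, and replacing it by
a stronger member of $\PP_\la$ produces an extension of $p$. For blocks which
reach $\la$, the order is checked separately on lower and upper parts.
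\end{lemma}

\begin{proof}
Clauses (r2), (r3) and (b3) at a limit cardinal above $\la$ do not depend on
the lower part. Each instance of (b2) concerns a single $\mu$. Clause (r1)
at $\nu=\la$ survives when $w_\la$ grows. New top marks come from the upper
part only.
\end{proof}

\begin{lemma}\label{indep}
Let $g\sq\PP_\sg$ be generic over a model $M\supseteq L$, and let $k\ge1$.
Then $b_k$ does not belong to the extension of $M$ generated by the rows
other than the $k$th.
\end{lemma}

\begin{proof}
Let $p$ be a block. Let $q$ be a block with empty $k$th row which extends $p$
in the other rows, and let $t\supseteq t^p_k$ be a $k$-companion of $t^q_0$.
Insert in $q$ the $k$th row of $p$, with $t$ in place of $t_k^p$. By (b1) for
$p$, the instances of (b2) and (b3) for $k$ are the same as in $p$. So we get
a common extension of $p$ and $q$. Thus the blocks with empty $k$th row form
a complete subforcing. Given a name for a string in this subforcing, choose
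$q$ deciding its bit at $\al=\lh t^p_k$, with $\lh t^q_0>\al$. Then give $t$
the opposite bit at $\al$.
\end{proof}

\section{Decoding in small models}\label{dec}

Let $\chi$ be suitable, and let $G$ be a directed set of blocks of $L_\chi$
with base $\sg$. We do not assume that $G\in L_\chi$. Write
$S_{k\mu},w_{k\nu},K_{k\nu},b_k$ for the unions of the corresponding data of
its members. If every task of $L_\chi$ beginning with $\nu$ is settled by a
member of $G$, then
\begin{equation}\label{read}
R_\nu(K_{k\nu})=w_{k\nu}\quad\text{in the sense of }L_\chi .
\end{equation}
Indeed, once $\xi$ enters a restraint no further marks appear on $a^\nu_\xi$,
so the marks on it are bounded. If $\xi$ never enters a restraint then its
bit is $0$ and the marks are unbounded.

\begin{theorem}\label{decode}
Let $\mu\in[\sg,\ka_\chi)$ be a cardinal of $L_\chi$, and suppose that every
task of $L_\chi$ with $\nu>\mu$ is settled by a member of $G$. Let $k\ge1$,
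and let $\beta$ be suitable with $(\mu^+)^{L_\chi}<\beta\le\chi$. If
$N=L_\beta[S_{0\mu},S_{k\mu}]$ satisfies $\ZF^-$, then it $k$-accepts
$\ang{\mu,S_{0\mu},S_{k\mu}}$. For $\beta=\chi$ the outputs are $b_0$ and
$b_k$.
\end{theorem}

\begin{proof}
As $L_\beta$ has a largest cardinal, there is a largest cardinal $\eta$ of
$L_\chi$ below $\beta$. We have $\eta>\mu$. The two levels have the same
bounded subsets of $\eta$, and the same cardinals up to $\eta$. So either
$\ka_\beta=\ka_\chi\le\eta$, or else $\eta<\ka_\chi$ and $\eta\le\ka_\beta$.
By induction, using \eqref{read} and (r2), the decoding in $N$ reproduces
$S_{0\mu'}$ and $S_{k\mu'}$ for all $\mu'$ with
$\mu\le\mu'<\min\{\eta,\ka_\chi\}$.

\emph{Case 1: $\ka_\beta=\ka_\chi$.} By \eqref{read} the outputs are the
restrictions of $b_0$ and $b_k$ to $(\ka_\beta^+)^{L_\beta}$. They form a
branch of $T^\beta_k$ by Remark~\ref{loc}.

\emph{Case 2: $\ka_\beta=\eta<\ka_\chi$.} Apply (b3) in $L_\chi$, with
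$\la=\eta$, to a member of $G$ whose tops exceed $\eta$. The model mentioned
there satisfies $\ZF^-$, being an inner model of $N$ of the form $L[A]^N$.

\emph{Case 3: $\eta<\ka_\beta$ and $\eta<\ka_\chi$.} Put
$\ga=(\eta^+)^{L_\beta}$. Then $\ga<(\eta^+)^{L_\chi}$ by the choice of
$\eta$. Let $S$ be $S_{0\eta}$ or $S_{k\eta}$. We claim that $S$ accumulates
at $\ga$ and that $N$ decodes the list $S\res\ga$ at $\eta$.

If $\eta$ is a successor cardinal then step (d1) computes the first $\ga$
bits of the word of $S$. So $S(\al)\in N$ for each $\al<\ga$, and
$\hgt S(\al)<\ga$ by Remark~\ref{kill}. This gives the claim. If $\eta$ is a
limit cardinal, suppose that (d2) has produced an initial part of $S$ of
length $\delta<\ga$. The function $f^\eta_\delta$ is the same in $L_\beta$
and $L_\chi$. So by (r2) the next record of $S$ is the union of a tail of the
records which $N$ consults. It belongs to $N$, and hence is a record of
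$L_\beta$, of height below $\ga$. Thus (d2) follows $S$ until the length
$\ga$ is reached, and the claim holds again.

Now apply (b2) in $L_\chi$ to a member of $G$ whose lists at $\eta$ are
longer than $\ga$. The inner model
$L_\beta[S_{0\eta}\res\ga,S_{k\eta}\res\ga]$ of $N$ $k$-accepts these two
lists, and its decoding is the remainder of the decoding in $N$.
\end{proof}

\section{The product forcing}\label{prod}

A \emph{base function} is a map $\sg$ from a set $I\sq\ka$ to the infinite
successor cardinals below $\ka$, such that $|\{i:\sg(i)\le\mu\}|\le\mu$ for
every infinite $\mu$. Let $\PP(\sg)$ be the product of the forcings
$\PP_{\sg(i)}$, $i\in I$, with supports of size less than $\ka$. It has size
at most $\ka^+$, and it adds strings $b_{ik}$. A forcing, in any model, is
\emph{small} if it is equivalent to one whose domain is a bounded subset
of $\ka$.

\begin{lemma}\label{factor}
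Let $\sg\le\sg'$ be base functions on a bounded set $I$. Taking upper parts
at the cardinals $\sg'(i)$ is a projection from a dense subset of $\PP(\sg)$
to $\PP(\sg')$, and its quotients are small.
\end{lemma}

\begin{proof}
It is a projection by Lemma~\ref{split}. By the same lemma, two conditions of
a quotient with the same lower parts are compatible with the same conditions.
There are fewer than $\ka$ systems of lower parts.
\end{proof}

Let $\EE\sq L_{\ka^{++}}$ be any ${<}\ka$-closed forcing, possibly trivial.

\begin{theorem}\label{dist}
Let $\la<\ka$ be an infinite successor cardinal with $\sg(i)\ge\la$ for all
$i$. Then any intersection of $\la$ open dense subsets of
$\PP(\sg)\times\EE$ is dense.
\end{theorem}

\begin{proof}
Fix a condition $p^0$ and open dense sets $D_j$, $j<\la$. Put
$x=\ang{\sg,\EE,\la,p^0,\ang{D_j}_j}$, and let $\theta_j$ be the successor
of $\ka^{+(4+j)}$. For cardinals $\mu\in[\la,\ka)$ let $X^j_\mu$ be the
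Skolem hull of $\mu\cup\{x\}$ in $L_{\theta_j}$.

We define a decreasing sequence $\ang{p^j}_{j\le\la}$. Given $p^j$, let
$\rho^j$ be the supremum of $\la$ and the tops of the blocks in its support.
Let $p^{j+1}$ be the $<_L$-least extension of $p^j$ in $D_j$ such that, for
each $i$ in the support of $p^j$, the block $p^{j+1}(i)$ settles
\begin{itemize}
\item[$-$] all tasks $\ang{\mu^+,\xi,\al}$ with $\sg(i)\le\mu\le\rho^j$ and
$\xi,\al\in X^j_\mu$;
\item[$-$] all tasks $\ang{\ka,\xi,\al}$ with $\xi,\al\in X^j_{\rho^j}$.
\end{itemize}
It exists by Lemma~\ref{settle}. At a limit $\ell\le\la$ take unions of all
data in the blocks, and the $<_L$-least lower bound in $\EE$. We have only to
show that these unions are blocks.

Fix a limit $\ell$ and an index $i$ in the support of some $p^j$, $j<\ell$.
Let $S_{k\mu}$ be the lists of the union at $i$. Clauses (r1), (r2) and (b1)
are inherited, since $\ell\le\la$ and the trees are ${<}\ka$-closed. It
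remains to check (r3), (b2) and (b3).

The construction of $p^j$ takes place in $L_{\theta_j}$, and a single formula
defines $p^j$ there from $x$ and $j$. In particular $p^j,\rho^j\in X^j_\la$.
It follows that $\rho=\sup_{j<\ell}\rho^j$ is a limit cardinal and is the top
of every row of the union. For a cardinal $\mu\in[\sg(i),\rho]$ put
$X_\mu=\bigcup_{j<\ell}X^j_\mu$. This union is increasing, and
$X_\mu\cap L_{\theta_j}\prec L_{\theta_j}$ for $j<\ell$. Let
$\pi_\mu:X_\mu\to L_{\beta_\mu}$ be the collapse and put
$\chi_\mu=\pi_\mu(\ka^{++})$. Then $\chi_\mu$ is the largest suitable ordinal
not exceeding $\beta_\mu$. We have $i\in X_\mu$, because the set
$\{i':\sg(i')\le\sg(i)\}$ belongs to $X_\mu$ and has size at most $\mu$. We
need three observations.
\begin{itemize}
\item[(A)] $X_\rho\cap\ka=\rho$, so that $\pi_\rho(\ka)=\rho$. Every task in
$X_\mu$ with $\nu>\mu$ is settled by some $p^j(i)$, $j<\ell$.
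\end{itemize}
Indeed each element of $X_\rho$ lies in $X^j_{\rho^j}$ for all large $j$.
This gives the first assertion, and the second for $\nu=\ka$. If $\nu<\ka$
then $\nu=\mu'^+$ with $\mu\le\mu'<\rho$, and $X_\mu\sq X_{\mu'}$.
\begin{itemize}
\item[(B)] If $\mu<\rho$ then $\mu\in X_\mu$ and
$\lh S_{k\mu}=X_\mu\cap\mu^+=\pi_\mu(\mu^+)$ for all $k$.
\end{itemize}
Here $\mu\in X_\mu$ by Lemma~\ref{hull}. So the lengths of the $\mu$-lists of
each $p^j(i)$ belong to $X_\mu$. They are cofinal in $X_\mu\cap\mu^+$ by (A).
\begin{itemize}
\item[(C)] Any level of height above $\beta_\mu$ contains the functions
$\mu'\mapsto\lh S_{k\mu'}$, $\mu'<\mu$. In such a level $\pi_\mu(\mu^+)$ has
cardinality $\mu$ if $\mu<\rho$, and $\rho$ is singular if $\mu=\rho$.
\end{itemize}
To see this, note that the ordinals $\pi_\mu(\theta_j)$, $j<\ell$, are the
successor cardinals of $L_{\beta_\mu}$ from $\pi_\mu(\theta_0)$ on. So by the
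uniform definition of $p^j$, such a level contains the sequence
$\ang{\pi_\mu(p^j(i))}_{j<\ell}$. The map $\pi_\mu$ fixes the lists of
$p^j(i)$ at all cardinals $\mu'\le\mu$, and $\pi_\rho$ fixes the tops. As
$\ell\le\mu$ and $\ell<\rho$, (C) follows.

\emph{Clause} (r3). Let $\mu\in(\sg(i),\rho]$ be a limit cardinal and
$\delta=\lh S_{k\mu}$. If $\mu<\rho$ then $\delta$ is the successor of $\mu$
in $L_{\beta_\mu}$. If $\mu=\rho$ then $\mu$ is regular in $L_{\beta_\mu}$.
Either way $\mathfrak N^\mu_\delta$ has height above $\beta_\mu$, and (C)
applies.

\emph{Clause} (b2). The instances not inherited from some $p^j(i)$ have
$\mu<\rho$ and $\ga=\pi_\mu(\mu^+)$. Then $\beta\le\beta_\mu$ by (C), so
$\beta\le\chi_\mu$. By (A) and elementarity, Theorem~\ref{decode} applies to
$\chi_\mu$ and $G=\{\pi_\mu(p^j(i)):j<\ell\}$. The $\mu$-lists of this $G$
are exactly the lists $S_{k\mu}$, so (b2) holds.

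\emph{Clause} (b3). The instances not inherited have $\ka_\beta=\rho$. Again
$\beta\le\chi_\rho$ by (C). Use \eqref{read} for $\chi_\rho$, the set
$G=\{\pi_\rho(p^j(i)):j<\ell\}$, and $\nu=\rho=\ka_{\chi_\rho}$. It shows
that the top marks of rows $0$ and $k$ yield a branch of $T_k^{\chi_\rho}$.
In the sense of $L_\beta$ they yield its restriction, which is a branch of
$T^\beta_k$ by Remark~\ref{loc}.
\end{proof}

\begin{corollary}\label{cover}
Let $\sg$ be any base function, $\la<\ka$ an infinite successor cardinal, and
$\CC$ a forcing of size at most $\la$. In any extension by
$\PP(\sg)\times\EE\times\CC$,
\begin{enumerate}
\item[\rm(i)] the range of any map from $\la$ to the ordinals is included in
a constructible set of $L$-cardinality at most $\la$;
\item[\rm(ii)] every real belongs to the subextension generated by $\CC$ and
the coordinates $i$ with $\sg(i)<\la$.
\end{enumerate}
In particular $\ka$ remains a regular limit cardinal.
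\end{corollary}

\begin{proof}
Let $p\in\PP(\sg)\times\EE$, and let $D_\al$, $\al<\la$, be open dense in the
whole product. There are fewer than $\la$ indices $i$ with $\sg(i)<\la$, and
we may assume that the blocks of $p$ at these indices reach $\la$. Split
these blocks at $\la$. The upper part of a condition $r\le p$ is then a
member of $\PP(\sg')\times\EE$, where $\sg'(i)=\max\{\sg(i),\la\}$. There are
at most $\la$ systems of stems.

For $\al<\la$, a system of stems $s$ and $c\in\CC$, let $H_{\al sc}$ be the
set of upper parts of those $r\le p$ which have stems $s$ and satisfy
$\ang{r,c}\in D_\al$. By Theorem~\ref{dist} the upper part of $p$ has an
extension $v$ such that, for each triple, either $v$ extends a member of
$H_{\al sc}$ or no member of $H_{\al sc}$ extends $v$. In the first case fix
a witness $r_{\al sc}$. Let $q$ be $p$ with its upper part replaced by $v$.

Suppose that $r\le q$ has stems $s$ and that $\ang{r,c}\in D_\al$. Then
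$r_{\al sc}$ is defined. It is compatible with $r$: just add its lower
restraints to those of $r$. So for each $\al$ the conditions
$\ang{r_{\al sc},c}\in D_\al$, at most $\la$ in number, are pre-dense below
$q$. This proves (i). For a generic filter containing $q$, membership of
$\ang{r_{\al sc},c}$ depends only on $\CC$ and the coordinates with
$\sg(i)<\la$. This proves (ii). The last claim follows from (i), as $\la$ can
be taken arbitrarily large below $\ka$.
\end{proof}

\begin{definition}
A \emph{coding forcing} is a forcing $\PP(\sg)\times\CC$, where the domain
$I$ of $\sg$ is bounded in $\ka$ and $\CC\in L_\ka$.
\end{definition}

Up to renaming indices, the product of two coding forcings is again one.

\begin{corollary}\label{only1}
A coding forcing preserves $\ka^+$ and $\ka^{++}$. In the extension, the only
branches of $T_k$, $k\ge1$, are the pairs $\ang{b_{i0},b_{ik}}$, $i\in I$.
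\end{corollary}

\begin{proof}
The forcing has size at most $\ka^+$, and the strings $t_k$ define a
projection onto $\QQ(I)$. Two conditions of the quotient with the same lists
and the same $\CC$-coordinate are compatible. So the quotient is a union of
$\ka$ linked sets, and it preserves $\ka^+$. By Lemma~\ref{only0} it remains
to see that it adds no branch $\dot y$. For each $\al<\ka^+$ pick a condition
in the generic filter which decides $\dot y\res\al$. One linked set contains
these conditions for unboundedly many $\al$. The branch is then the union of
all values decided by members of this set, so it is not new.
\end{proof}

\section{Good models and amalgamation}\label{good}

\textbf{From now on we work in an extension $V^*$ of $L$ by
$\Col(\om,\ka^{+5})$.} The models considered below are extensions of $L$ by
forcings of size at most $\ka^{++}$. So $V^*$ contains all the generic
filters over them which we need, and it is a $\Col(\om,\ka^{+5})$-extension
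of each of them. By homogeneity, \emph{any statement about $V^*$ with
parameters in such a model can be expressed in that model}, uniformly.

We use three standard facts on models of $\ZFC$.
\begin{itemize}
\item[(F1)] If $M\sq N$ and $h$ is generic over $N$ for a forcing in $M$,
then $N\cap M[h]=M$.
\item[(F2)] If $M\sq M'\sq M[g]$, where $g\sq\mathbb A$ is generic over $M$,
then $M[g]$ is a generic extension of $M'$ by a suborder of $\mathbb A$.
\item[(F3)] If $\zeta$ is infinite and $|\mathbb A|\le|\zeta|$, then
$\mathbb A\times\Col(\om,\zeta)$ is equivalent to $\Col(\om,\zeta)$.
\end{itemize}

\begin{definition}
Let $M=L[m]$ and $M'=L[m']$, where $m,m'$ are bounded subsets of $\ka$. Call
$M'$ a \emph{tame extension} of $M$ if $M\sq M'\sq M[g]$ for some $g$ generic
over $M$ for a coding forcing. A \emph{tame model} is a tame extension
of $L$.
\end{definition}

Coding forcings are always those of $L$. They are not reinterpreted in $M$.

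\begin{lemma}\label{tame}
\begin{enumerate}
\item[\rm(i)] If $M'$ is a tame extension of $M$ and $h$ is generic over $M'$
for a coding forcing, then the witness $g$ can be chosen so that $h$ is
generic over $M[g]$. Hence tame extension is a transitive relation.
\item[\rm(ii)] In a tame model $\ka$ is inaccessible, $\ka^+$ and $\ka^{++}$
are regular, and small forcing adds no branches to the trees $T_k$.
\item[\rm(iii)] Let $M$ be tame, and let $g$ be generic over $M$ for a coding
forcing. The branches of $T_k$, $k\ge1$, in $M[g]\smallsetminus M$ are
exactly the pairs $\ang{b_{i0},b_{ik}}$ added by $g$. No $b_{i0}$ belongs
to $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (F2), some condition of a forcing in $M'$ forces that the extension
has the form $M[g]$. Choose a generic filter containing it over $M'[h]$, and
use the product lemma.

(ii) Use Corollaries~\ref{cover} and~\ref{only1}, and GCH above $\sup m$ in
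$L[m]$. The claim on small forcing is proved as in Corollary~\ref{only1}.

(iii) By (i), take $L[g_0]\supseteq M$ over which $g$ is generic. Apply
Corollary~\ref{only1} to $g_0\times g$. A branch in $M[g]$ is either one of
the listed pairs or lies in $L[g_0]\cap M[g]=M$. Finally $b_{i0}\notin M$ by
genericity.
\end{proof}

Fix a recursive injection $\#:\om^{<\om}\to\om\smallsetminus\{0\}$. For
$c\in\om^\om$ and $\ve<2$ let
$U(c,\ve)=\{\#(\ang\ve^\frown c\res n):n<\om\}$. None of these sets is
included in another. A real $c$ is \emph{unbounded over} $M$ if no function
in $M$ eventually dominates it.

\begin{definition}
The \emph{pattern} of a string $b\in M$ in a tame model $M$ is the set of all
$k\ge1$ such that $M$ contains a branch of $T_k$ of the form $\ang{b,b'}$.
Put
\[
\Gamma_\ve(M)=\{c:U(c,\ve)\text{ is a pattern in }M\}\sq M .
\]
The model $M$ is \emph{good} if every nonempty pattern in it has the form
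$U(c,\ve)$, and $\Gamma_0(M)\cap\Gamma_1(M)=\varnothing$. For good models,
$M\ext M'$ means that $M'$ is a tame extension of $M$ and that every real in
$\Gamma_1(M')\smallsetminus\Gamma_1(M)$ is unbounded over $M$.
\end{definition}

By Lemma~\ref{tame}(iii), the pattern of $b\in M$ is the same in all tame
extensions of $M$. So the sets $\Gamma_\ve$ only grow, and $\ext$ is a
partial order. The model $L$ is good, since by Lemma~\ref{only0} with
$I=\varnothing$ all its patterns are empty.

\begin{definition}\label{dcert}
A \emph{certificate} for $\ang{c,\ve}$ consists of ordinals $\mu<\ga<\ka$ and
a sequence of sets $Z_k\sq L_\ga$, $k\in\{0\}\cup U(c,\ve)$, with the
following property. Whenever $k\in U(c,\ve)$, $\beta>\ga$ is suitable, and
$L_\beta[Z_0,Z_k]\models\ZF^-$, this model $k$-accepts $\ang{\mu,Z_0,Z_k}$.
\end{definition}

\begin{lemma}\label{sound}
If a good model $M$ contains a certificate for $\ang{c,\ve}$ then
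$c\in\Gamma_\ve(M)$.
\end{lemma}

\begin{proof}
Take $\beta=\ka^{++}$. It is regular in $M$, so every $L_\beta[Z_0,Z_k]$
satisfies $\ZF^-$. The output $b$ of $Z_0$ does not depend on $k$, and its
pattern in $M$ includes $U(c,\ve)$. As $M$ is good, the pattern equals
$U(c,\ve)$.
\end{proof}

The next lemma codes a real by omitting generic objects.

\begin{lemma}\label{add}
Let $M$ be good, let $h$ be generic over $M$ for some $\CC\in L_\ka$, and let
$c\in M[h]\cap\om^\om$ and $\ve<2$. Assume that $c\notin\Gamma_{1-\ve}(M)$.
If $\ve=1$, assume also that $c$ is in $\Gamma_1(M)$ or is unbounded over
$M$. Then some $M'\sqsupseteq M$ contains $h$ and a certificate for
$\ang{c,\ve}$.
\end{lemma}

\begin{proof}
Let $\mu=\aleph_1$ and $\ga=\aleph_2$. Let $g\sq\PP_\mu$ be generic over
$M[h]$, and let $Z_k$ be the union of the $\mu$-lists in its $k$th row. Put
\[
M'=M[h][\ang{Z_k:k\in\{0\}\cup U(c,\ve)}] .
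\]
This is a tame extension of $M$. By Lemma~\ref{settle}, every task is settled
in $g$. So Theorem~\ref{decode}, with $\chi=\ka^{++}$, shows that we have a
certificate and that $\ang{b_0,b_k}\in M'$ for $k\in U(c,\ve)$. For the other
$k\ge1$ we have $b_k\notin M'$ by Lemma~\ref{indep}. By
Lemma~\ref{tame}(iii), $b_0$ is the only string in $M'\smallsetminus M$ with
a nonempty pattern, and this pattern is $U(c,\ve)$. The assumptions on $c$
now give that $M'$ is good and $M\ext M'$.
\end{proof}

\begin{lemma}\label{amal}
Suppose that $M\ext M_1\sq M[g_1]$ and $M\ext M_2\sq M[g_2]$, where $g_1,g_2$
are mutually generic over $M$ for coding forcings. Then the model $M_3$
generated by $M_1$ and $M_2$ is good, and $M_1,M_2\ext M_3$.
\end{lemma}

\begin{proof}
We have $M_3\sq M_1[g_2]\cap M_2[g_1]$, so $M_3$ is a tame extension of both
models. By Lemma~\ref{tame}(iii), a branch of $T_k$, $k\ge1$, in $M_3$ lies in
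$M[g_1]$ or in $M[g_2]$. By (F1),
\[
M[g_1]\cap M_1[g_2]=M_1\quad\text{and}\quad M[g_2]\cap M_2[g_1]=M_2 ,
\]
so the branch lies in $M_1$ or in $M_2$. Thus the nonempty patterns of $M_3$
are those of $M_1$ and $M_2$, and
$\Gamma_\ve(M_3)=\Gamma_\ve(M_1)\cup\Gamma_\ve(M_2)$.

Suppose that $c\in\Gamma_1(M_1)\cap\Gamma_0(M_2)$. Then $c\in M$ by (F1). So
$c$ is not unbounded over $M$, and $c\in\Gamma_1(M)\sq\Gamma_1(M_2)$, which
is impossible. By symmetry $M_3$ is good.

It remains to see that a real $c\in M[g_2]$ unbounded over $M$ is unbounded
over $M[g_1]$; the other case is symmetric. Let $p$ force over $M$ that
$\dot c$ is unbounded over $M$. For each $q\le p$ there are infinitely many
$n$ such that $\dot c(n)$ has infinitely many possible values below $q$,
since otherwise $M$ has a bound. So for any $f\in\om^\om\cap M[g_1]$ and any
$n_0$, the conditions forcing $\dot c(n)>f(n)$ for some $n\ge n_0$ are dense
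below $p$.
\end{proof}

\section{The extension: a $\Delta^1_3$ set without the Baire
property}\label{model}

Let $\sg^*(i)=\aleph_{i+1}$ for $i<\ka$. Let $\EE$ consist of the
constructible sequences of elements of $\ka\times\ka^{++}$ of length less
than $\ka$, ordered by extension. Fix a pair $\ang{G,e}$ generic over $L$ for
\[
\bigl(\PP(\sg^*)\times\Col(\om,{<}\ka)\bigr)\times\EE ,
\]
so that $e:\ka\to\ka\times\ka^{++}$. By Corollary~\ref{cover} and the
$\ka$-chain condition of the L\'evy collapse, $\ka$ is regular in $L[G][e]$.
Let $G_{\eta\eta'}$ be the restriction of $G$ to the blocks and the collapse
coordinates with indices in $[\eta,\eta')$. For $\eta\le\eta'<\ka$ it is
generic over $L[G_{0\eta}]$ for a coding forcing.

\begin{definition}\label{dW}
We define bounded sets $m_\al\sq\ka$, models $M_\al=L[m_\al]$ and ordinals
$\eta_\al<\ka$, for $\al<\ka$. Put $m_0=\varnothing$ and $\eta_0=0$.

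If $e(\al)=\ang{\eta,\xi}$, put $\eta_{\al+1}=\max\{\eta_\al,\eta\}$, and let
$m$ be the $\xi$th element in the canonical wellordering of
$L[m_\al,G_{\eta_\al\eta_{\al+1}}]$. If $m$ is a bounded subset of $\ka$ and
$M_\al\ext L[m]$, put $m_{\al+1}=m$. Otherwise put $m_{\al+1}=m_\al$.

At a limit $\delta$ put $\eta_\delta=\sup_{\al<\delta}\eta_\al$, and let
$m_\delta$ code $\ang{m_\al}_{\al<\delta}$ by G\"odel pairing.

Finally let $W=L[\ang{m_\al}_{\al<\ka}]$ and
$\Gamma_\ve=\bigcup_{\al<\ka}\Gamma_\ve(M_\al)$.
\end{definition}

\begin{lemma}\label{chain}
If $\al\le\delta<\ka$ then $M_\delta\sq M_\al[G_{\eta_\al\eta_\delta}]$ and
$M_\al\ext M_\delta$.
\end{lemma}

\begin{proof}
The model $M_\al$ contains $\ang{m_{\al'}}_{\al'\le\al}$, and
$e\res\delta\in L$. The relation $\ext$ can be expressed in any of our
models. So the recursion from $\al$ to $\delta$ can be carried out in
$M_\al[G_{\eta_\al\eta_\delta}]$, which gives the inclusion. In particular
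$M_\al\sq L[G_{0\eta_\al}]$. Hence $G_{\eta_\al\eta_\delta}$ is generic over
$M_\al$, and $M_\delta$ is a tame extension of $M_\al$.

The second claim is proved by induction on $\delta$, and only the limit case
needs an argument. By Corollary~\ref{only1}, a branch of $T_k$, $k\ge1$, in
$M_\delta$ comes from a block with index $i<\eta_\delta$. Take $\al<\delta$
with $i<\eta_\al$. The branch lies in
$L[G_{0\eta_\al}]\cap M_\al[G_{\eta_\al\eta_\delta}]$, which is $M_\al$ by
(F1). So every nonempty pattern of $M_\delta$ occurs in an earlier model, and
$\Gamma_\ve(M_\delta)=\bigcup_{\al<\delta}\Gamma_\ve(M_\al)$. The claim now
follows from the inductive hypothesis.
\end{proof}

\begin{lemma}\label{rich}
Let $\mathcal D$ be a family of good models, definable in $V^*$ from
parameters in $M_{\al_0}$. Suppose that every $M\sqsupseteq M_{\al_0}$ has a
$\ext$-extension in $\mathcal D$. Then $M_\al\in\mathcal D$ for some
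$\al\ge\al_0$.
\end{lemma}

\begin{proof}
We use the genericity of $e$ over $L[G]$. Let $s\in\EE$ extend $e\res\al_0$.
Run Definition~\ref{dW} along $s$ in place of $e$. Let $M$ and $\eta$ be the
model and the ordinal obtained at stage $\lh s$. Lemma~\ref{chain} applies to
this run as well, so $M_{\al_0}\ext M\sq L[G_{0\eta}]$. It suffices to extend
$s$ by one term so that the next model is in $\mathcal D$.

By assumption, some condition $\ang{p,c}$ of a coding forcing
$\PP(\sg)\times\CC$ forces over $M$ that there is a bounded $m\sq\ka$ with
$M\ext L[m]\in\mathcal D$. Let $I$ be the domain of $\sg$. There are a
constructible injection $j:I\to[\eta,\ka)$ with $\sg'=\sg^*\circ j\ge\sg$,
and a condition $p'\le p$, such that the upper part of $p'$ at $\sg'$ belongs
to the filter $G'\sq\PP(\sg')$ copied from $G$ by $j$. This holds by density,
since the range of $j$ can be put outside the support of any given condition.

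The filter $G'$ is generic over $M$. By Lemma~\ref{factor}, the product of
the quotient $\PP(\sg)/G'$ with $\CC$ is small. By (F3), a large enough
collapse coordinate of $G$ supplies a generic filter for it over $M[G']$
containing $\ang{p',c}$. So for some $\eta'<\ka$ the model
$M[G_{\eta\eta'}]$ contains a set $m$ as required. By condensation its index
$\xi$ in the canonical wellordering is below $\ka^{++}$. Extend $s$ by
$\ang{\eta',\xi}$.
\end{proof}

\begin{lemma}\label{reals}
We have $\om_1^W=\ka$. Every real of $W$ lies in some $M_\al$, and each
$M_\al$ has only countably many reals in $W$.
\end{lemma}

\begin{proof}
The cardinal $\ka$ is regular in $W\sq L[G][e]$. If $M$ is good and $h$ is
generic over $M$ for $\Col(\om,\zeta)$, $\zeta<\ka$, then $M\ext M[h]$ by
Lemma~\ref{tame}(ii). So $\zeta$ is countable in $W$ by Lemma~\ref{rich}. Let
$B\sq\ka$ code $\ang{m_\al}_{\al<\ka}$ by G\"odel pairing. By condensation
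each real of $W=L[B]$ lies in some $L[B\cap\zeta]$, $\zeta<\ka$, hence in
some $M_\al$. The last claim holds because $\ka$ is inaccessible in $M_\al$.
\end{proof}

\begin{lemma}\label{delta}
In $W$, the sets $\Gamma_0$ and $\Gamma_1$ are complementary lightface
$\Sigma^1_3$ sets.
\end{lemma}

\begin{proof}
They are disjoint by Lemma~\ref{chain}. Let $c\in M_\al\cap\om^\om$. Put
$\ve=1$ if $c\in\Gamma_1(M_\al)$, and $\ve=0$ otherwise. In the second case
$c\notin\Gamma_1(M)$ for all $M\sqsupseteq M_\al$, as $c$ is not unbounded
over $M_\al$. So in both cases Lemma~\ref{add} applies to every
$M\sqsupseteq M_\al$, and by Lemma~\ref{rich} there is a certificate for
$\ang{c,\ve}$ in $W$. On the other hand, any certificate in $W$ is
hereditarily countable there and thus belongs to some $M_\delta$. By
Lemma~\ref{sound} we conclude that the two sets are complementary, and that
\[
c\in\Gamma_\ve\iff W\text{ contains a certificate for }\ang{c,\ve}.
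\]

It suffices to check Definition~\ref{dcert} for $\beta<\om_1^W$. Indeed, from
any counterexample $L_\beta[Z_0,Z_k]$ we get a countable one by collapsing a
countable elementary submodel which includes $L_\ga\cup\{\ga,Z_0,Z_k\}$.
Thus being a certificate is $\Pi_1$ over the hereditarily countable sets,
without parameters. So $\Gamma_\ve$ is $\Sigma_2$ over them, that is,
$\Sigma^1_3$.
\end{proof}

\begin{lemma}\label{irreg}
In $W$, the set $\Gamma=\Gamma_1$ meets every superperfect set and has
countable intersection with every compact set.
\end{lemma}

\begin{proof}
A compact set is bounded by a function in some $M_\al$. By
Lemma~\ref{chain}, its intersection with $\Gamma$ is included in $M_\al$.
Now let $T\in M_\al$ be a superperfect tree and let $M\sqsupseteq M_\al$.
Cohen forcing over $M$ adds a real $c\in[T]$ unbounded over $M$. By
Lemmas~\ref{add} and~\ref{sound}, $c\in\Gamma_1(M')$ for some
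$M'\sqsupseteq M$. Apply Lemma~\ref{rich}.
\end{proof}

\section{Measurability and Theorem~\ref{main}}\label{meas}

We need to know that the order $\ext$ can be restarted from a random
extension, however the random real arose. The proof is postponed to the last
section.

\begin{theorem}[random-real stability]\label{stab}
If $M\ext M'$ and $z\in M'$ is random over $M$, then $M[z]$ is good and
$M[z]\ext M'$.
\end{theorem}

In this section a \emph{formula} is a constructible infinitary formula with
finitely many free variables, all variables ranging over $\om^\om$. Formulas
are built from the atomic ones $x(n)=l$, where $n,l<\om$, by negation,
disjunctions of arbitrary set size, and $\exists x$.

\begin{lemma}\label{ram}
In $W$, every set of reals in $L(\RR)$ has the form $\{z:\varphi(a,z)\}$ for
a formula $\varphi$ and a finite tuple $a$ of reals.
\end{lemma}

\begin{proof}
This is the usual ramified analysis of $L(\RR)$. By recursion on $\al$ one
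defines terms with finitely many real variables, so that $L_\al(\RR)$
consists of the values of the terms of rank below $\al$. At the same time one
translates membership and equality between terms into formulas. A quantifier
over $L_\al(\RR)$ becomes a disjunction over the terms of rank below $\al$,
with real quantifiers over their arguments. Neither the terms nor the
translation depend on which reals exist, so the recursion takes place in $L$.
\end{proof}

\begin{definition}
For a good model $M$ and reals $a\in M$ we define $M\Vdash^*\varphi(a)$ in
$V^*$, by recursion on $\varphi$. For atomic $\varphi$ it means that
$\varphi(a)$ is true. Further,
\begin{itemize}
\item[$-$] $M\Vdash^*\neg\varphi(a)$ iff not $M\Vdash^*\varphi(a)$;
\item[$-$] $M\Vdash^*\bigvee_j\varphi_j(a)$ iff $M\Vdash^*\varphi_j(a)$ for
some $j$;
\item[$-$] $M\Vdash^*\exists x\,\psi(a,x)$ iff $M'\Vdash^*\psi(a,y)$ for some
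$M'\sqsupseteq M$ and some real $y\in M'$.
\end{itemize}
\end{definition}

\begin{lemma}\label{inv}
If $M\ext M_1$ and $a\in M$, then $M\Vdash^*\varphi(a)$ iff
$M_1\Vdash^*\varphi(a)$.
\end{lemma}

\begin{proof}
Argue by induction on $\varphi$. Only the case of $\exists x\,\psi$ needs
attention, and there the direction from $M_1$ to $M$ follows from the
transitivity of $\ext$. Suppose that $M\Vdash^*\exists x\,\psi(a,x)$. Then
some condition of a coding forcing forces over $M$ that the extension
includes a model $M_2\sqsupseteq M$ with a real $y$ such that
$M_2\Vdash^*\psi(a,y)$. Let $M_1\sq M[g_1]$ witness tameness, and choose a
generic filter $g_2$ over $M[g_1]$ containing that condition. Take such $M_2$
and $y$ in $M[g_2]$. Lemma~\ref{amal} gives $M_3\sqsupseteq M_1,M_2$. By the
inductive hypothesis $M_3\Vdash^*\psi(a,y)$. Hence
$M_1\Vdash^*\exists x\,\psi(a,x)$.
\end{proof}

\begin{lemma}\label{truth}
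If $a\in M_\al$, then $\varphi(a)$ holds in $W$ iff
$M_\al\Vdash^*\varphi(a)$.
\end{lemma}

\begin{proof}
We use induction again, and again only $\exists x\,\psi$ matters. A witness
$y\in W$ lies in some $M_\delta\sqsupseteq M_\al$, and then
$M_\delta\Vdash^*\psi(a,y)$ by the inductive hypothesis. Conversely, let
$M_\al\Vdash^*\exists x\,\psi(a,x)$. Let $\mathcal D$ consist of the good
models $M\ni a$ such that $M\Vdash^*\psi(a,y)$ for some $y\in M$. By
Lemma~\ref{inv}, every $\ext$-extension of $M_\al$ has a further extension in
$\mathcal D$. By Lemma~\ref{rich} some $M_\delta$ is in $\mathcal D$, and the
inductive hypothesis gives a witness in $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, modulo Theorem~\ref{stab}]
The model is $L(\RR)^W$. It satisfies $\ZF+\DC$ and has the same reals as
$W$. So (ii) holds by Lemmas~\ref{delta} and~\ref{irreg}.

To prove (i), let $X=\{z\in2^\om:\varphi(a,z)\}$ as in Lemma~\ref{ram}, and
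let $a\in M=M_\al$. Suppose that $z\in W$ is random over $M$. Take
$\delta\ge\al$ with $z\in M_\delta$. Then $M[z]\ext M_\delta$ by
Theorem~\ref{stab}. By Lemmas~\ref{truth} and~\ref{inv},
\[
z\in X\iff M_\delta\Vdash^*\varphi(a,z)\iff M[z]\Vdash^*\varphi(a,z).
\]
The last statement is expressed in $M[z]$ by a fixed set-theoretic formula
about $z$, with parameters in $M$. Let $B$ be a Borel set, coded in $M$,
which represents its Boolean value in the measure algebra. Then $X$ and $B$
agree on the reals random over $M$. By Lemma~\ref{reals} almost all reals of
$W$ are random over $M$. Hence $X$ is measurable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{equi}]
In a model of (FS), $\om_1$ is inaccessible in $L$ by~\cite{Sh84}. For the
converse, force over the model of Theorem~\ref{main} with the countable
partial functions from $\om_1$ to $\RR$. This wellorders the reals, so the
extension satisfies $\ZFC$. By $\DC$ and countable closure, no reals and no
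$\om$-sequences of ordinals are added. By homogeneity, every set of reals
definable from such a sequence lies in the ground model, and so it is
measurable. The set $\Gamma$ is still a $\Delta^1_3$ set without the Baire
property.
\end{proof}

\section{The proof of the random-real stability theorem}

Let $M\ext M'\sq M[g]$, where $g\sq\PP(\sg)\times\CC$ is generic over $M$,
and let $z\in M'$ be random over $M$. Then $M[z]$ is a tame extension of $M$.
The measure algebra of $M$ is small, so $M[z]$ has the same branches as $M$
by Lemma~\ref{tame}(ii). Thus $M[z]$ is good and
$\Gamma_1(M[z])=\Gamma_1(M)$. Every function in $\om^\om\cap M[z]$ is
dominated by one in $M$. So the reals in
$\Gamma_1(M')\smallsetminus\Gamma_1(M[z])$ are unbounded over $M[z]$. It
remains to prove the following.

\begin{lemma}
$M'$ is a tame extension of $M[z]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{tame}(i), choose $g_0\sq\PP(\sg_0)\times\CC_0$, generic over
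$L$, such that $M\sq L[g_0]$ and $g$ is generic over $L[g_0]$. Let $\la<\ka$
be an infinite successor cardinal above $|\CC_0|$ and all values of $\sg$ and
$\sg_0$. Let $\sg'$ be the constant function $\la$ on the domain of $\sg$,
and let $g'\sq\PP(\sg')$ be the generic filter obtained from $g$ by taking
upper parts.

By Corollary~\ref{cover}(ii), every real of $L[g_0][g']$ lies in $L[g_0]$. By
(F1), $M[g']$ therefore has the same reals as $M$. So it has the same measure
algebra, and $z$ is random over $M[g']$. By the product lemma $g'$ is generic
over $M[z]$.

By Lemma~\ref{factor}, $M[g]$ is an extension of $M[g']$ by a small forcing.
By (F2) it is also an extension of $M[z][g']$ by a small forcing. Let
$\zeta<\ka$ be large enough, and let $h$ be $\Col(\om,\zeta)$-generic over
$M[g]$. By (F3),
\[
M'\sq M[g][h]=M[z][g'][h']
\]
for some $h'$ which is $\Col(\om,\zeta)$-generic over $M[z][g']$. The pair
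$\ang{g',h'}$ is generic over $M[z]$ for the coding forcing
$\PP(\sg')\times\Col(\om,\zeta)$, as required.
\end{proof}

This completes the proofs of Theorems~\ref{stab} and~\ref{main}.

\end{document}
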